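# Irreducible Koopman representations for probability preserving actions of countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A probability preserving action is called irreducible if its Koopman representation is irreducible on the orthogonal complement to the constants. We prove that a countably infinite amenable group has a faithful irreducible action if and only if it is ICC. For such a group, both a generic action and a generic mixing action are irreducible. We also construct free irreducible actions of all countable acylindrically hyperbolic ICC groups and all countable Zariski dense subgroups of $\mathrm{PSL}_n(\mathbb R)$.

## 0. Introduction

Let $G$ be a countably infinite group and let $(X,\mu)$ be a standard nonatomic probability space. By an *action* of $G$ we mean a $\mu$-preserving action $T=(T_g)_{g\in G}$ on $X$. It determines the Koopman representation
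$$\kappa_T(g)f:=f\circ T_g^{-1}$$
in the space $L^2_0$ of square integrable functions with zero mean. We say that $T$ is *irreducible* if $\kappa_T$ is. Thus the translates of any single nonconstant function span, together with the constants, a dense subspace of $L^2(X,\mu)$. This paper is about the groups that possess such actions.

The question of when $\kappa_T$ is irreducible is discussed by Glasner [Gl] and was posed by Vershik [Ve, Problem 4], who remarked that the known examples are rare. The standard ones come from dense subgroups of the group of all $\mu$-preserving transformations (see [Gl] and [DuGr, §2.3]). Much more is known for quasiinvariant measures: irreducible Koopman representations have been found on boundaries of negatively curved spaces [BaMu] and of rooted trees [DuGr], [DaDu]. In particular, Danilenko and Dudko [DaDu] obtained a continuum of them for branch groups satisfying a finitarity condition. They also showed that the invariant measure on the boundary of the tree yields only sums of finite dimensional representations [DaDu, Proposition 6.3].

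There is one elementary obstruction. A group with a faithful irreducible action is *ICC*, i.e. all its nontrivial conjugacy classes are infinite (Proposition 1.2). We show that in three large classes of groups there is no other.

**Main Result (see Theorems 5.1, 5.2 and 7.4).**

**(A)** *For a countably infinite amenable group $G$, the following are equivalent:*

- (i) *$G$ is ICC.*
- (ii) *$G$ has a faithful irreducible action.*
- (iii) *A generic action of $G$ is irreducible.*
- (iv) *A generic mixing action of $G$ is irreducible.*

*If these hold, there is a continuous family $T^\omega$, $\omega\in\{0,1\}^{\mathbb N}$, of free mixing irreducible actions with the following properties. Each $\kappa_{T^\omega}$ is weakly equivalent to the regular representation, and $\kappa_{T^\omega}$, $\kappa_{T^{\omega'}}$ are unitarily equivalent exactly when $\omega$, $\omega'$ are tail equivalent.*

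**(B)** *Let a countable group $G$ be either acylindrically hyperbolic and ICC, or Zariski dense in $\mathrm{PSL}_n(\mathbb R)$, $n\ge2$. Then $G$ has a free irreducible action by automorphisms of the compact group $(\mathbb Z/2\mathbb Z)^{\mathbb N}$.*

It follows that a finitely generated amenable group has an irreducible action if and only if it is not virtually nilpotent. Part (A) applies to every amenable weakly branch group, for instance to the Grigorchuk group. For these groups we get a family of representations as in [DaDu], without any finitarity condition and from *invariant* probabilities, though necessarily on a space other than the boundary of the tree. Part (B) covers torsion-free nonelementary hyperbolic groups and $\mathrm{SL}_3(\mathbb Z)$. We do not know whether every countable ICC group has a free irreducible action.

Another consequence is that a generic action of an amenable ICC group has trivial centralizer, no nontrivial factors, and only two ergodic 2-fold self-joinings. In contrast, a generic $\mathbb Z$-action has roots of all orders [Ki] and has nontrivial factors [Ag].

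To prove (A) we restate irreducibility as a lower bound for the Fourier–Stieltjes norms of matrix coefficients. We then approximate a given action by means of a random configuration on a large Følner set. Under left translations this configuration imitates the action, while under right translations it is almost invariant. The ICC property makes these two requirements compatible. Our use of that property is related to the switching elements of [FrHaTaVa] and [ErKa]. The passage from a configuration to an action is a form of Broder's min-wise hashing [Br].

A different method is needed for (B), since a generic action of a Kazhdan group is not even ergodic [Ke, §12]. We construct actions on vector spaces over $\mathbb F_2$ that are *highly linearly transitive* in the terminology of [BrScTh]. The step-by-step scheme is modelled on the constructions of highly transitive permutation actions by Hull and Osin [HuOs] and by Gelander, Glasner and Soifer [GeGlSo].

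Section 1 contains the irreducibility criterion and the necessity of the ICC condition. In Section 2 we turn finite configurations into actions. Sections 3 and 4 contain the construction and analysis of the random configurations, and (A) is deduced in Section 5. In Section 6 we reduce (B) to a ping-pong property, which is verified in Section 7.

## 1. Spaces of actions and a criterion of irreducibility

### 1.1. Weak and leash topologies

For an action $T$ and $f,h\in L^2_0$, let
$$\phi^T_{f,h}(g):=\langle\kappa_T(g)f,h\rangle=\int_X f(y)\overline{h(T_gy)}\,d\mu(y).$$
Denote by $\mathrm{Act}(G)$ the set of all actions, with the weakest topology in which all the maps $T\mapsto\phi^T_{f,h}(g)$ are continuous. An action is *mixing* if every $\phi^T_{f,h}$ belongs to $c_0(G)$. The set $\mathrm{Mix}(G)$ of mixing actions carries the *leash topology*, the weakest one in which all the maps $T\mapsto\phi^T_{f,h}\in c_0(G)$ are norm continuous. Both spaces are Polish [Ke], [Ti]. A property is *generic* if it holds on a comeager subset.

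Let $Z:=[0,1]^G$ and let $\zeta$ be the product of Lebesgue measures. The Bernoulli shift on $Z$ is given by $(gz)(x):=z(g^{-1}x)$. Denote by $\mathcal B\subset\mathrm{Mix}(G)$ the set of actions isomorphic to it. For a finite partition $\mathcal P$ of $X$, let $L^2_0(\mathcal P)$ be the space of $\mathcal P$-measurable functions in $L^2_0$.

For each $g$, the condition that $T_g$ has a null set of fixed points is a $G_\delta$ condition [Ke, §10]. The product of $T$ with the Bernoulli shift is free, and it is mixing if $T$ is. For any $\mathcal P$, this product has an isomorphic copy with the same coefficients as $T$ on $L^2_0(\mathcal P)$. Hence the free actions form a dense $G_\delta$ in both $\mathrm{Act}(G)$ and $\mathrm{Mix}(G)$.

### 1.2. The Fourier–Stieltjes norm

Let $\phi=\langle\pi(\cdot)\xi,\eta\rangle$ be a coefficient of a unitary representation $\pi$ of $G$. Put
$$\|\phi\|_B:=\sup\Big\{\Big|\sum_g a(g)\phi(g)\Big| : a\in\mathbb C[G],\ \|a\|_{C^*(G)}\le1\Big\}.$$
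The coefficients form a Banach algebra under this norm and pointwise multiplication [Ey]. By the Kaplansky density theorem,
$$\|\phi\|_B=\sup\{|\langle A\xi,\eta\rangle| : A\in\pi(G)'',\ \|A\|\le1\}.\tag{1-1}$$
In particular, $\|\phi\|_\infty\le\|\phi\|_B\le\|\xi\|\|\eta\|$.

Fix a countable set $\mathcal D$ of simple functions that is dense in the unit sphere of $L^2_0$.

**Proposition 1.1.** *An action $T$ is irreducible if and only if $\|\phi^T_{f,h}\|_B>1/4$ for all $f,h\in\mathcal D$. Each of these inequalities defines an open subset of $\mathrm{Act}(G)$ and of $\mathrm{Mix}(G)$.*

*Proof.* If $T$ is irreducible then all these norms equal $1$ by (1-1). Conversely, the inequalities imply that $\|\phi^T_{f,h}\|_B\ge1/4$ for all unit vectors $f,h$. Hence no two nonzero invariant subspaces are orthogonal. Finally, $T\mapsto\|\phi^T_{f,h}\|_B$ is a supremum of continuous functions. ∎

### 1.3. A necessary condition

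**Proposition 1.2.** *Let $T$ be irreducible. Then every 2-fold self-joining of $T$ is a convex combination of $\mu\otimes\mu$ and the diagonal measure $\mu_\Delta$. Moreover, $T$ has no nontrivial factors, its centralizer is trivial, and $G/\ker T$ is an infinite ICC group.*

*Proof.* The Markov operator of a self-joining commutes with $\kappa_T$, so it is a real scalar $t$ on $L^2_0$. Hence the joining is $t\mu_\Delta+(1-t)\mu\otimes\mu$. Since $\mu_\Delta\perp\mu\otimes\mu$, we have $0\le t\le1$. A nontrivial factor would give a nontrivial invariant subspace of $L^2_0$.

Let $C$ be a nonempty finite set of invertible $\mu$-preserving transformations that is invariant under conjugation by every $T_g$. The average of their graph measures is a self-joining singular to $\mu\otimes\mu$. Therefore it equals $\mu_\Delta$, and $C=\{I\}$. This applies to an element of the centralizer and to a finite conjugacy class of $G/\ker T$. The latter group is infinite because $T$ is ergodic and $\mu$ is nonatomic. ∎

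## 2. From finite configurations to Bernoulli actions

Let $\lambda$ be the left regular representation of $G$. For a nonempty finite set $F\subset G$ and a.e. $z\in Z$, denote by $m_F(z)$ the point of $F$ at which $z|_F$ is minimal. It is uniformly distributed on $F$. Functions on $F$ are extended by zero to $G$.

**Lemma 2.1.** *Let $\xi,\eta:F\to\mathbb C$ have zero sums. Then, for each $g\in G$,*
$$\int_Z\xi(m_F(g^{-1}z))\,\overline{\eta(m_F(z))}\,d\zeta(z)=\frac{\langle\lambda_g\xi,\eta\rangle}{\#(F\cup gF)}.$$

*Proof.* We have $\xi(m_F(g^{-1}z))=(\lambda_g\xi)(m_{gF}(z))$. Condition on the point $x:=m_{F\cup gF}(z)$. If $x\in F\cap gF$ then $m_F(z)=m_{gF}(z)=x$, and these points contribute the right-hand side. If $x\in gF\setminus F$ then $m_{gF}(z)=x$, while $m_F(z)$ is still uniform on $F$. The contribution vanishes because $\eta$ has zero sum. The case $x\in F\setminus gF$ is symmetric. ∎

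For a configuration $w:F\to X$ and bounded Borel functions $f,h$ on $X$, let
$$\Phi^w_{f,h}(g):=\frac1{\#F}\sum_{x\in F\cap g^{-1}F}f(w(x))\overline{h(w(gx))}=\frac{\langle\lambda_g(f\circ w),h\circ w\rangle}{\#F}.$$
Put $\psi_F(g):=\#(F\cap gF)/\#F$. Then $\#(F\cup gF)=(2-\psi_F(g))\#F$. As $\psi_F$ is a coefficient of a unit vector,
$$\|2-\psi_F\|_B\le3.\tag{2-1}$$

**Proposition 2.2.** *Let $\mathcal P$ be a finite partition of $X$ into sets of positive measure. Let $w_n:F_n\to X$ be configurations such that*
$$\#w_n^{-1}(P)/\#F_n\to\mu(P)\quad\text{for each }P\in\mathcal P.\tag{2-2}$$
*Then there are $T^n\in\mathcal B$ such that, for all $f,h\in L^2_0(\mathcal P)$,*
$$\big\|(2-\psi_{F_n})\phi^{T^n}_{f,h}-\Phi^{w_n}_{f,h}\big\|_B\to0.$$

*Proof.* The sets $(w_n\circ m_{F_n})^{-1}(P)$ partition $Z$, and their measures tend to $\mu(P)$. Hence there are measure space isomorphisms $\iota_n:Z\to X$ with
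$$\zeta\big(\iota_n^{-1}(P)\,\triangle\,(w_n\circ m_{F_n})^{-1}(P)\big)\to0,\qquad P\in\mathcal P.$$
Let $T^n$ be the image of the Bernoulli shift under $\iota_n$.

For $f\in L^2_0(\mathcal P)$, obtain $f_n:F_n\to\mathbb C$ from $f\circ w_n$ by subtracting its average. These averages tend to $0$ by (2-2). Therefore
$$\|f\circ\iota_n-f_n\circ m_{F_n}\|_{L^2(\zeta)}\to0\quad\text{and}\quad(\#F_n)^{-1/2}\|f_n-f\circ w_n\|_{\ell^2}\to0.$$
Apply Lemma 2.1 to $f_n$ and $h_n$. By (1-1) and (2-1), replacing these functions as above changes the two sides by $o(1)$ in $\|\cdot\|_B$. ∎

## 3. Two-sided coordinates on Følner sets of ICC groups

In this section and the next, $G$ is amenable and ICC. Fix a Følner sequence $(F_n)_{n=1}^\infty$ with $F_n=F_n^{-1}$ [Na]. It is almost invariant on both sides.

Let $\alpha_{n,s}$ be the distribution of $x^{-1}sx$ for $x$ uniform in $F_n$. By symmetry, it is also the distribution of $xsx^{-1}$.

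**Lemma 3.1.** *If $s\ne1$ then $\|\alpha_{n,s}\|_2^2\le\|\alpha_{n,s}\|_\infty\to0$.*

*Proof.* The nonempty fibers of $x\mapsto x^{-1}sx$ are the cosets $Cx$ of the centralizer $C$ of $s$, which has infinite index. Take $g_1,\dots,g_k$ such that the cosets $g_iC$ are distinct. The sets $g_iCx$ are disjoint, so
$$k\,\#(F_n\cap Cx)=\sum_i\#(g_iF_n\cap g_iCx)\le\#F_n+\sum_i\#(g_iF_n\setminus F_n).$$
Thus $\limsup_n\|\alpha_{n,s}\|_\infty\le1/k$ for every $k$. ∎

**Lemma 3.2.** *Let $\epsilon>0$ and let $S,R,D,E$ be nonempty finite subsets of $G$ with*
$$\sum_{s\in S}\#(sD\triangle D)<\frac\epsilon2\#D,\qquad\sum_{r\in R}\#(Er\triangle E)<\frac\epsilon2\#E.\tag{3-1}$$
*Then for all large $n$ one can choose factorizations*
$$x=d(x)c(x)e(x),\qquad d(x)\in D,\ c(x)\in G,\ e(x)\in E,$$
*of the points $x\in F_n$ so that more than $(1-\epsilon)\#F_n$ of these points satisfy, for all $s\in S$ and $r\in R$,*
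$$sx,xr\in F_n,\quad c(sx)=c(xr)=c(x),\quad e(sx)=e(x),\quad d(xr)=d(x).\tag{3-2}$$

*Proof.* Call $x$ *regular* if the map $(d,e)\mapsto d^{-1}xe^{-1}$ is injective on $(D\cup S^{-1}D)\times(E\cup ER^{-1})$. If $x$ is not regular, then it satisfies one of finitely many equations $x^{-1}ux=v$ with $u\ne1$. By Lemma 3.1, all but $o(\#F_n)$ points $x\in F_n$ are regular and satisfy $Sx\cup xR\subset F_n$.

For a random $z\in Z$, put $c(x):=m_{D^{-1}xE^{-1}}(z)$. Let $(d(x),e(x))$ be the first pair, in a fixed ordering of $D\times E$, such that $x=d(x)c(x)e(x)$.

Let $x$ be regular and $s\in S$. The sets $D^{-1}xE^{-1}$ and $D^{-1}sxE^{-1}$ are the images of $D\times E$ and $s^{-1}D\times E$ under the above injective map. Hence $c(sx)\ne c(x)$ with probability at most $\#(sD\triangle D)/\#D$. If $c(sx)=c(x)$, then injectivity gives $e(sx)=e(x)$. Likewise, $c(xr)\ne c(x)$ with probability at most $\#(Er\triangle E)/\#E$, and $c(xr)=c(x)$ implies $d(xr)=d(x)$.

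So for large $n$ the expected proportion of points violating (3-2) is less than $\epsilon$. It remains to fix a suitable $z$. ∎

**Definition 3.3.** The nonempty fibers of $c$, of $(c,d)$ and of $(c,e)$ in $F_n$ are called *cells*, *rows* and *columns* respectively.

A cell has at most $N:=\#D\cdot\#E$ points. If $x$ and $x'$ lie in one cell then
$$x'=sxr,\quad\text{where }s=d(x')d(x)^{-1}\in DD^{-1},\ \ r=e(x)^{-1}e(x')\in E^{-1}E.\tag{3-3}$$
They lie in one row if and only if $s=1$, and in one column if and only if $r=1$.

## 4. Random configurations and an approximation theorem

### 4.1. First and second moments

Fix an action $T$, the data $\epsilon,S,R,D,E$ of Lemma 3.2, and the factorizations it provides. Let $y_c$, $c\in G$, be independent random points of $X$ with distribution $\mu$. Define a random configuration $w=w_n:F_n\to X$ by
$$w(x):=T_{d(x)}y_{c(x)}.$$
It is constant on each row.

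Let $f,h$ be bounded unit vectors in $L^2_0$. For $x,x'\in F_n$,
$$\mathbb E\,f(w(x))\overline{h(w(x'))}=\begin{cases}\phi^T_{f,h}(d(x')d(x)^{-1})&\text{if }c(x)=c(x'),\\0&\text{otherwise.}\end{cases}\tag{4-1}$$

Let $\tau$ be the canonical trace on the von Neumann algebra $\lambda(G)''$, and let $\|\cdot\|_1$, $\|\cdot\|_2$ be the associated norms. Thus $\|\sum a_g\lambda_g\|_2$ is the $\ell^2$-norm of $(a_g)$. Put
$$W_f:=(\#F_n)^{-1/2}\sum_{x\in F_n}f(w(x))\lambda_x.$$
Then $\mathbb E\|W_f\|_2^2=1$ and
$$\Phi^w_{f,h}(g)=\langle\lambda_gW_f\delta_1,W_h\delta_1\rangle=\tau(\lambda_gW_fW_h^*).\tag{4-2}$$
All limits below are taken as $n\to\infty$, with the other data fixed.

**Lemma 4.1.** *There are functions $\theta_n:G\to[0,1]$ and operators $L_n\in\lambda(G)''$, independent of $f$ and $h$, such that:*

- (i) *$\theta_n>1-\epsilon$ on $S$, $\theta_n=0$ outside $DD^{-1}$, and $\|\mathbb E\Phi^w_{f,h}-\theta_n\phi^T_{f,h}\|_2\to0$.*
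- (ii) *$\tau(L_n\lambda_r)>1-\epsilon$ for $r\in R$, and $\|\mathbb E\,W_f^*W_f-L_n\|_2\to0$.*

*Proof.* (i) Let $\theta_n(g)$ be the proportion of those $x\in F_n$ whose column contains $gx$. The first two claims follow from (3-2) and (3-3). By (4-1), these $x$ contribute exactly $\theta_n(g)\phi^T_{f,h}(g)$ to $\mathbb E\Phi^w_{f,h}(g)$.

Any other $x$ that contributes satisfies $gx=sxr$ as in (3-3), with $r\ne1$. So the modulus of the remainder is at most
$$\sum_{s\in DD^{-1}}\ \sum_{r\in E^{-1}E\setminus\{1\}}\alpha_{n,r}(s^{-1}g).$$
This function of $g$ tends to $0$ in $\ell^2(G)$ by Lemma 3.1.

(ii) Let $L_n:=(\#F_n)^{-1}\sum\lambda_{x^{-1}x'}$, where the sum is over the ordered pairs $(x,x')$ lying in one row. The inequality follows from (3-2). By (4-1), $L_n$ is the contribution of these pairs to $\mathbb E\,W_f^*W_f$, because $\phi^T_{f,f}(1)=1$.

Every other contributing pair satisfies (3-3) with $s\ne1$. Hence the coefficient of $\lambda_g$ in the remainder has modulus at most
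$$\sum_{s\in DD^{-1}\setminus\{1\}}\ \sum_{r\in E^{-1}E}\alpha_{n,s}(gr^{-1}).$$
Lemma 3.1 applies again. ∎

It is essential that the next bound does not depend on $R$ or $E$.

**Lemma 4.2.** $\limsup_n\mathbb E\|W_f^*W_f-L_n\|_2^2\le2(\#D)^2$.

*Proof.* Write $W_f=\sum_CV_C$, where $V_C$ collects the terms from the cell $C$. The $V_C$ are independent and have zero mean. Moreover, $\|V_C\|\le N\|f\|_\infty(\#F_n)^{-1/2}$. We have
$$W_f^*W_f-\mathbb E\,W_f^*W_f=\sum_C(V_C^*V_C-\mathbb E\,V_C^*V_C)+\sum_{\{C,C'\}}(V_C^*V_{C'}+V_{C'}^*V_C),$$
where the last sum is over unordered pairs of distinct cells. Each summand has zero mean in each of the variables $y_c$ on which it depends. Hence the summands are mutually orthogonal for the inner product $\mathbb E\,\tau(B^*A)$.

The first sum has squared norm at most $N^4\|f\|_\infty^4/\#F_n$, which tends to $0$. Put $K_C:=\mathbb E\,V_CV_C^*\ge0$. For $C\ne C'$, the trace property and independence give
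$$\mathbb E\|V_C^*V_{C'}\|_2^2=\mathbb E\,\tau(V_CV_C^*V_{C'}V_{C'}^*)=\tau(K_CK_{C'}).$$
So the squared norm of the second sum is at most
$$4\sum_{\{C,C'\}}\tau(K_CK_{C'})\le2\Big\|\sum_CK_C\Big\|_2^2=2\|\mathbb E\,W_fW_f^*\|_2^2=2\|\mathbb E\Phi^w_{f,f}\|_2^2.$$
By Lemma 4.1(i), this is at most $2\#(DD^{-1})+o(1)$. Now use Lemma 4.1(ii). ∎

### 4.2. A lower bound for the Fourier–Stieltjes norm

We need the following classical fact (see [Ha, Lemma 2.10]).

**Powers–Størmer inequality.** *If $A,B\in\lambda(G)''$ are positive then $\|A-B\|_2^2\le\|A^2-B^2\|_1$.*

**Lemma 4.3.** *If $\#R\ge(\#D)^2/\epsilon$ then $\liminf_n\mathbb E\|\Phi^w_{f,h}\|_B\ge1-3\sqrt\epsilon$.*

*Proof.* Let $b:=(\#R)^{-1}\sum_{r\in R}\lambda_r$. Then $\|b\|_2=(\#R)^{-1/2}\le\sqrt\epsilon/\#D$. For $r\in R$, Lemma 4.1(ii) yields
$$\mathbb E\|W_f-W_f\lambda_r\|_2^2=2-2\operatorname{Re}\mathbb E\,\tau(W_f^*W_f\lambda_r)\le2\epsilon+o(1).$$
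By convexity, $\mathbb E\|W_f(1-b)\|_2^2\le2\epsilon+o(1)$. The same holds for $h$.

Put $Y:=W_f^*W_f-W_h^*W_h$. Writing $Y=Y(1-b)+Yb$, we obtain
$$\|Y\|_1\le\|W_f\|_2\|W_f(1-b)\|_2+\|W_h\|_2\|W_h(1-b)\|_2+\|Y\|_2\|b\|_2.$$
By the Cauchy–Schwarz inequality, each of the first two terms has expectation at most $\sqrt{2\epsilon}+o(1)$. Since $L_n$ is the same for $f$ and $h$, Lemma 4.2 gives $\mathbb E\|Y\|_2\le2\sqrt2\,\#D+o(1)$. Therefore
$$\mathbb E\|Y\|_1\le4\sqrt{2\epsilon}+o(1).$$

Take the polar decompositions $W_f=U_f|W_f|$ and $W_h=U_h|W_h|$. Use (4-2) and (1-1) with $A=U_hU_f^*$, and then the Powers–Størmer inequality:
$$\|\Phi^w_{f,h}\|_B\ge\tau(|W_f||W_h|)\ge\tfrac12\big(\|W_f\|_2^2+\|W_h\|_2^2-\|Y\|_1\big).$$
The expectation of the right-hand side is at least $1-2\sqrt{2\epsilon}-o(1)$. ∎

### 4.3. Approximation

**Theorem 4.4.** *Let $G$ be amenable and ICC, and let $f,h\in\mathcal D$. Then the set*
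$$\{T'\in\mathcal B:\|\phi^{T'}_{f,h}\|_B>1/4\}$$
*is dense in $\mathrm{Act}(G)$ and in $\mathrm{Mix}(G)$.*

*Proof.* Let $\mathcal O$ be a neighborhood of an action $T$ in one of these spaces. Choose a finite partition $\mathcal P$ with $f,h\in L^2_0(\mathcal P)$, an orthonormal basis $\mathcal E$ of $L^2_0(\mathcal P)$, a number $0<\epsilon<1/144$ and a nonempty finite set $S$ as follows. In the case of $\mathrm{Act}(G)$, we require that $\mathcal O$ contain every $T'$ such that
$$|\phi^{T'}_{u,v}(g)-\phi^T_{u,v}(g)|<3\epsilon,\qquad u,v\in\mathcal E,\tag{4-3}$$
for all $g\in S$. In the case of $\mathrm{Mix}(G)$, we require that $\mathcal O$ contain every mixing $T'$ satisfying (4-3) for all $g\in G$, and that $|\phi^T_{u,v}|<\epsilon$ outside $S$.

Now choose $D$ satisfying the first inequality in (3-1), then $R$ with $\#R\ge(\#D)^2/\epsilon$, and then $E$ satisfying the second inequality. Consider the corresponding random configurations $w_n$.

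Each of the quantities $\Phi^{w_n}_{u,v}(g)$ and $\#w_n^{-1}(P)/\#F_n$ depends on at most $\#F_n$ of the independent variables $y_c$. Changing one variable changes the quantity by at most $K/\#F_n$, where $K$ does not depend on $n$ or $g$. By the bounded differences inequality [Mc], a deviation from the mean exceeding $(\#F_n)^{-1/4}$ has probability at most $4\exp(-K^{-2}\sqrt{\#F_n})$. Only the at most $(\#F_n)^2$ elements $g\in F_nF_n^{-1}$ matter. So with probability tending to $1$, none of these deviations occurs.

The random variables $\|\Phi^{w_n}_{f,h}\|_B$ are bounded by $\|f\|_\infty\|h\|_\infty$. Hence, by Lemmas 4.1(i) and 4.3, we can fix realizations $w_n$ that satisfy (2-2) and
$$\|\Phi^{w_n}_{u,v}-\theta_n\phi^T_{u,v}\|_\infty\to0\quad(u,v\in\mathcal E),\qquad\liminf_n\|\Phi^{w_n}_{f,h}\|_B\ge1-3\sqrt\epsilon>\frac34.$$

Let $T^n\in\mathcal B$ be given by Proposition 2.2. By (2-1), $\|\phi^{T^n}_{f,h}\|_B>1/4$ for large $n$. Also,
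$$\Big\|\phi^{T^n}_{u,v}-\frac{\theta_n}{2-\psi_{F_n}}\,\phi^T_{u,v}\Big\|_\infty\to0.$$
The factor $\theta_n/(2-\psi_{F_n})$ takes values in $[0,1]$. For large $n$ it exceeds $1-2\epsilon$ on $S$, because $\psi_{F_n}\to1$ pointwise. Therefore $T^n$ eventually satisfies (4-3) on $S$, and in the mixing case on all of $G$. Thus $T^n\in\mathcal O$. ∎

## 5. Irreducible actions of amenable groups

**Theorem 5.1.** *For a countably infinite amenable group $G$, the following are equivalent:*

- (i) *$G$ is ICC.*
- (ii) *$G$ has a faithful irreducible action.*
- (iii) *The irreducible actions form a dense $G_\delta$ in $\mathrm{Act}(G)$.*
- (iv) *The irreducible mixing actions form a dense $G_\delta$ in $\mathrm{Mix}(G)$.*

*Proof.* By Proposition 1.1, Theorem 4.4 and the Baire theorem, (i) implies (iii) and (iv). Each of these implies (ii), since freeness is generic. Proposition 1.2 shows that (ii) implies (i). ∎

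A Borel equivalence relation is *smooth* if its classes are the fibers of a Borel map to a standard Borel space.

**Glimm–Effros dichotomy [HaKeLo].** *If a Borel equivalence relation on a Polish space is not smooth, then the tail equivalence relation on $\{0,1\}^{\mathbb N}$ embeds in it continuously.*

**Theorem 5.2.** *Let $G$ be amenable and ICC. There is a continuous map $\{0,1\}^{\mathbb N}\ni\omega\mapsto T^\omega\in\mathrm{Mix}(G)$ such that:*

- (i) *Each $T^\omega$ is free and irreducible.*
- (ii) *$\kappa_{T^\omega}$ and $\kappa_{T^{\omega'}}$ are unitarily equivalent if and only if $\omega(n)=\omega'(n)$ for all large $n$.*
- (iii) *Each $\kappa_{T^\omega}$ is weakly equivalent to $\lambda$.*

*Proof.* The free irreducible actions form a dense $G_\delta$ subset $\mathcal I$ of $\mathrm{Mix}(G)$. For $f,h\in\mathcal D$, let $\mathcal C_{f,h}$ be the set of pairs $(T,T')\in\mathrm{Mix}(G)^2$ for which some contraction $J$ intertwines $\kappa_T$ with $\kappa_{T'}$ and satisfies $|\langle Jf,h\rangle|\ge1/2$. This set is closed, because the contractions are compact in the weak operator topology. By Schur's lemma, unitary equivalence on $\mathcal I$ is the relation $\mathcal I^2\cap\bigcup_{f,h}\mathcal C_{f,h}$. Hence it is Borel.

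If $T'\in\mathcal B$ then $\kappa_{T'}$ is contained in a multiple of $\lambda$. It has no irreducible subrepresentation, since $\lambda(G)''$ is a $\mathrm{II}_1$ factor. So for $T\in\mathcal I$, the $T$-section of $\mathcal C_{f,h}$ misses the dense set $\mathcal B$. Consequently every unitary equivalence class in $\mathcal I$ is meager.

Since $\mathcal B$ is a dense conjugacy class, the conjugation action of the group of $\mu$-preserving transformations is topologically transitive on $\mathrm{Mix}(G)$, and hence on $\mathcal I$. Therefore each conjugation invariant Borel map from $\mathcal I$ to a standard Borel space is constant on a comeager set. It follows that unitary equivalence on $\mathcal I$ is not smooth. The dichotomy gives (i) and (ii).

By amenability, every representation of $G$ is weakly contained in $\lambda$. Conversely, let $T$ be free and let $S\subset G\setminus\{1\}$ be finite. There are sets $A$ of arbitrarily small positive measure with $T_sA\cap A=\emptyset$ for $s\in S$. The coefficients of the normalized functions $1_A-\mu(A)$ approximate $\delta_1$ on $S\cup\{1\}$. This proves (iii). ∎

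**Corollary 5.3.**

- (i) *A generic action of an amenable ICC group has trivial centralizer and no nontrivial factors. Its only ergodic 2-fold self-joinings are $\mu_\Delta$ and $\mu\otimes\mu$.*
- (ii) *An amenable group has an irreducible action if and only if it has an infinite ICC quotient. For a finitely generated amenable group, this means that it is not virtually nilpotent.*
- (iii) *Theorems 5.1 and 5.2 provide free mixing irreducible actions of every countable amenable weakly branch group.*

*Proof.* Claim (i) and the first part of (ii) follow from Theorem 5.1 and Proposition 1.2. A finitely generated group has no infinite ICC quotient exactly when it is virtually nilpotent (see [FrHaTaVa] or [ErKa, Introduction]).

For (iii), let $g\ne1$ be an element of a weakly branch group $G$. Choose a cylinder $O$ in the boundary of the tree with $gO\cap O=\emptyset$. The elements of $G$ supported in $O$ form an infinite subgroup, and no nontrivial one commutes with $g$. So the centralizer of $g$ has infinite index, and $G$ is ICC. ∎

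**Corollary 5.4.** *Let $N_1\supset N_2\supset\cdots$ be normal subgroups of $G$ with trivial intersection, such that each $G/N_i$ is infinite, amenable and ICC. Then $G$ has a free irreducible action.*

*Proof.* Consider the closure of $\bigcup_i\mathrm{Act}(G/N_i)$ in $\mathrm{Act}(G)$. The irreducible actions form a dense $G_\delta$ in it. So do, for each $g\ne1$, the actions for which $T_g$ has a null set of fixed points. ∎

## 6. Highly linearly transitive actions

Every element of the free product $G*\langle t\rangle$, with $t$ of infinite order, has a unique *reduced form*
$$\gamma=\sigma_0t^{\epsilon_1}\sigma_1\cdots t^{\epsilon_k}\sigma_k,\qquad\sigma_i\in G,\ \ \epsilon_i=\pm1,\ \ k=k(\gamma)\ge0,\tag{6-1}$$
in which $\sigma_i\ne1$ whenever $0<i<k$ and $\epsilon_{i+1}=-\epsilon_i$. For $\Sigma\subset G$, let $\mathcal W(\Sigma)$ be the set of $\gamma$ with all $\sigma_i\in\Sigma$. For $g\in G$, let $\rho_g:G*\langle t\rangle\to G$ be the homomorphism that fixes $G$ and sends $t$ to $g$.

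**Definition 6.1.** A family $\mathcal T$ of subsets of $G$ is a *ping-pong family* if:

- (a) $\mathcal T$ contains $\{1\}$ and is closed under subsets, finite unions, and left and right translations.
- (b) For each $\Sigma\in\mathcal T$ there is $g\in G$ such that the restriction of $\rho_g$ to $\mathcal W(\Sigma)$ is finite-to-one, sends no nontrivial element to $1$, and has its image in $\mathcal T$.

In this section we assume that $G$ has a ping-pong family $\mathcal T$.

**Lemma 6.2.** *A nontrivial normal subgroup $N$ of $G$ does not belong to $\mathcal T$ and contains an element of infinite order.*

*Proof.* Take $s\in N\setminus\{1\}$. For every $g$, the word $tst^{-1}(gs^{-1}g^{-1})$ is a nontrivial element of $\mathcal W(N)\cap\ker\rho_g$. So $N\notin\mathcal T$. Now apply (b) to $\Sigma=\{1,s\}$. All positive powers of $stst^{-1}$ lie in $\mathcal W(\Sigma)$, so $sgsg^{-1}\in N$ has infinite order. ∎

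Let $M$ be a cyclic $\mathbb F_2[G]$-module with generator $m_0$. Call a linear functional $\ell:M\to\mathbb F_2$ *thin* if
$$\{x\in G:\ell(xm)\ne0\}\in\mathcal T\quad\text{for every }m\in M.$$
By (a), it suffices to check this for $m=m_0$, and the thin functionals form a $G$-invariant vector space. Call $M$ *good* if the thin functionals separate its points. The module $\mathbb F_2[G]$ is good, because its coordinate functionals are thin.

**Lemma 6.3.** *Let $M$ be good and let $Q\subset M\setminus\{0\}$ be finite. Let $(u_1,\dots,u_p)$ and $(v_1,\dots,v_p)$ be two linearly independent tuples in $M$. Then there are $g\in G$ and a good quotient of $M$ in which $gu_i=v_i$ for all $i$ and no element of $Q$ vanishes.*

*Proof.* Since $M$ is good, there are thin functionals $\alpha_i,\beta_i$ with $\alpha_i(u_j)=\beta_i(v_j)=\delta_{ij}$. Include them in a finite set $\mathcal L$ of thin functionals that has no common zero in $Q$. Let $Q'$ consist of $Q$, $m_0$ and all the $u_i,v_i$. The set
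$$\Sigma:=\{1\}\cup\{x\in G:\ell(xq)\ne0\text{ for some }\ell\in\mathcal L,\ q\in Q'\}$$
belongs to $\mathcal T$. Choose $g$ for it by (b).

Define linear operators on $M$ by
$$A_1m:=\sum_i\alpha_i(m)v_i,\qquad A_{-1}m:=\sum_i\beta_i(m)u_i.$$
For $\gamma$ as in (6-1), put $A(\gamma):=\sigma_0A_{\epsilon_1}\sigma_1\cdots A_{\epsilon_k}\sigma_k$. Then $A(\gamma x)=A(\gamma)x$ for $x\in G$. Moreover,
$$A(\gamma t)u_i=A(\gamma)v_i.\tag{6-2}$$
Indeed, if there is no cancellation in $\gamma t$ then $A(\gamma t)=A(\gamma)A_1$. Otherwise $A(\gamma)=A(\gamma t)A_{-1}$. In both cases (6-2) follows.

Let $\ell\in\mathcal L$ and $q\in Q'$. The value $\ell(A(\gamma)q)$ is a sum of products $\prod_{j=0}^k\ell_j(\sigma_jq_j)$ with $\ell_j\in\mathcal L$ and $q_j\in Q'$. So it vanishes unless $\gamma\in\mathcal W(\Sigma)$. Define
$$\ell'(m):=\sum_{\gamma\in\ker\rho_g}\ell(A(\gamma)m).$$
For $x\in G$ and $q\in Q'$ this reads
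$$\ell'(xq)=\sum_{\gamma\in\rho_g^{-1}(x)}\ell(A(\gamma)q).\tag{6-3}$$
By (b), only finitely many terms are nonzero. The vectors $xm_0$ span $M$, so $\ell'$ is a well defined linear functional.

By (6-3) and (b), $\ell'$ is thin and $\ell'(q)=\ell(q)$ for $q\in Q'$. By (6-2) and (6-3), $\ell'(xgu_i)=\ell'(xv_i)$ for all $x\in G$. Hence the quotient of $M$ by the submodule
$$\{m\in M:\ell'(xm)=0\text{ for all }x\in G,\ \ell\in\mathcal L\}$$
has the required properties. ∎

**Theorem 6.4.** *Let $G$ have a ping-pong family. Then $G$ acts faithfully and linearly on a countably infinite vector space $M$ over $\mathbb F_2$, transitively on the linearly independent $p$-tuples for every $p$. The dual action on $\widehat M\cong(\mathbb Z/2\mathbb Z)^{\mathbb N}$, with the Haar measure, is free and irreducible.*

*Proof.* First note that $G$ acts faithfully on every nonzero good module. Indeed, if $\ell$ is thin and $\ell(m)\ne0$, then the kernel of the action is contained in $\{x:\ell(xm)\ne0\}\in\mathcal T$. It is trivial by Lemma 6.2.

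Enumerate $G\setminus\{1\}$ as $s_1,s_2,\dots$. Also enumerate all pairs of finite tuples of equal length in $\mathbb F_2[G]$. We construct increasing left ideals $I_j$ and increasing finite sets $Q_j\subset\mathbb F_2[G]\setminus I_j$ such that $\mathbb F_2[G]/I_j$ is good. Start with $I_0=0$ and $Q_0=\{1\}$.

At step $j$, obtain $Q_j$ by adding to $Q_{j-1}$ an element of $(s_j-1)\mathbb F_2[G]\setminus I_{j-1}$. Such an element exists by faithfulness. If both tuples of the $j$-th pair are independent modulo $I_{j-1}$, apply Lemma 6.3 to them and to $Q_j$ to get $I_j$. Otherwise let $I_j:=I_{j-1}$.

Put $M:=\mathbb F_2[G]/\bigcup_jI_j$. The choice of the $Q_j$ makes $M$ faithful, and hence infinite. Tuples that are independent in $M$ are independent at every step, so the transitivity follows.

The nontrivial characters of $\widehat M$ form an orthonormal basis of $L^2_0$. Thus the Koopman representation is the permutation representation on $\ell^2(M\setminus\{0\})$. Over $\mathbb F_2$, any two distinct nonzero vectors are independent. So the matrix of an operator commuting with $G$ is constant on the diagonal and constant off the diagonal. The second constant is zero because $M$ is infinite. This proves irreducibility.

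The elements $s$ for which $(s-1)M$ is finite form a normal subgroup. Each of them satisfies a nonzero polynomial equation over $\mathbb F_2$, and hence has finite order. By Lemma 6.2, this subgroup is trivial. So for $s\ne1$ the fixed point set of $s$ in $\widehat M$, which is the annihilator of $(s-1)M$, is a closed subgroup of infinite index. It is therefore null. ∎

## 7. Groups with ping-pong families

### 7.1. Acylindrically hyperbolic groups

Let $G$ be acylindrically hyperbolic and ICC. In particular, it has no nontrivial finite normal subgroup. We use the following known facts (see [Os, Theorem 1.2], [Hu, §5], [DaGuOs, Chapters 4 and 6] and [BeBrFu, §2]).

The group $G$ has a hyperbolic Cayley graph on which it acts acylindrically and nonelementarily. There is a loxodromic element $a$ whose maximal virtually cyclic overgroup is $H:=\langle a\rangle$. The cosets $Y\in G/H$ are uniformly quasiconvex. The nearest point projection of one coset to another has uniformly bounded diameter.

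Let $d_Y(x,y)$ be the Hausdorff distance between the nearest point projections of $x$ and $y$ to $Y$. This is a pseudometric on $G$. We have $d_{gY}(gx,gy)=d_Y(x,y)$, and $d_H(1,a^N)\to\infty$ as $|N|\to\infty$. There is $\theta>0$ such that for all distinct cosets $Y,Y'$ and all $x\in G$, $y\in Y$ and $y',y''\in Y'$,
$$d_Y(y',y'')\le\theta,\tag{7-1}$$
$$\min\{d_Y(x,y'),\,d_{Y'}(x,y)\}\le\theta.\tag{7-2}$$
Here (7-2) is the Behrstock inequality. It follows from the bounded projections. Indeed, if $d_Y(x,y')$ is large, then a shortest path from $x$ to $Y'$ passes close to $Y$. So $x$ and $Y$ have nearby projections to $Y'$.

The projections are uniformly coarsely Lipschitz. Hence
$$\|x\|:=\sup_Yd_Y(1,x)$$
is finite for each $x\in G$. This function is symmetric and subadditive, and $d_Y(x,xy)\le\|y\|$. Call a subset of $G$ *bounded* if $\|\cdot\|$ is bounded on it.

**Lemma 7.1.** *For each $r>0$ there is $N$ with the following property. The products*
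$$w=u_0a^{\epsilon_1N}u_1\cdots a^{\epsilon_kN}u_k$$
*with $k\ge1$, $\epsilon_i=\pm1$, all $\|u_i\|\le r$ and $u_1,\dots,u_{k-1}\notin H$ are different from $1$ and form a bounded set.*

*Proof.* Choose $N$ with $L:=d_H(1,a^N)>2r+4\theta$. Put $q_0:=1$, $p_i:=q_{i-1}u_{i-1}$ and $q_i:=p_ia^{\epsilon_iN}$, so that $p_{k+1}=w$. Let $Y_i:=p_iH$ for $1\le i\le k$. Then consecutive $Y_i$ are distinct, and $d_{Y_i}(p_i,q_i)=L$.

We claim that $d_{Y_i}(1,p_i)\le r+\theta$. This is clear for $i=1$. If it holds for some $i<k$, then
$$d_{Y_i}(1,p_{i+1})\ge L-2r-\theta>\theta.$$
So $d_{Y_{i+1}}(1,q_i)\le\theta$ by (7-2), which gives the claim for $i+1$. Symmetrically, $d_{Y_i}(w,q_i)\le r+\theta$. Therefore
$$2\theta<d_{Y_i}(1,w)\le L+2r+2\theta.$$
In particular, $w\ne1$.

Let $Y$ be different from all the $Y_i$, and let $y\in Y$. For each $i$ there is $x_i\in\{1,w\}$ with $d_{Y_i}(x_i,y)>\theta$. By (7-2), both $d_Y(x_i,p_i)$ and $d_Y(x_i,q_i)$ are at most $\theta$. Put $x_0:=1$ and $x_{k+1}:=w$, and choose $i$ with $x_i=1$ and $x_{i+1}=w$. Then
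$$d_Y(1,w)\le d_Y(x_i,q_i)+r+d_Y(p_{i+1},x_{i+1})\le r+2\theta.$$
Thus $\|w\|\le L+2r+2\theta$. ∎

**Proposition 7.2.** *The bounded subsets of $G$ form a ping-pong family.*

*Proof.* Condition (a) is clear. Let $\Sigma\ni1$ be bounded. The set $\Sigma':=\Sigma^{-1}\Sigma$ is also bounded. Fix $b\notin H$ and put $c_i:=ba^{iK}$ for $i=1,2$. We claim that if $K$ is large, then for $\sigma\in\Sigma'$,
$$c_i\sigma c_j^{-1}\in H\quad\text{only if}\quad i=j\text{ and }\sigma=1.\tag{7-3}$$

Indeed, the inclusion means that $\sigma=a^{-iK}za^{jK}$ with $z\in b^{-1}Hb$. If $z=1$ then $\sigma=a^{(j-i)K}$, which lies outside $\Sigma'$ for large $K$ unless $i=j$. Suppose that $z\ne1$. By (7-1) applied to the coset $b^{-1}H$, we have $d_H(1,z')\le2\|b\|+\theta$ for all $z'\in b^{-1}Hb$. Taking for $z'$ the powers of $z$, we see that $z\notin H$. Now (7-1) applied to $zH$ gives
$$\|\sigma\|\ge d_H(a^{iK},za^{jK})\ge d_H(1,a^{iK})-2\|b\|-2\theta.$$
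This is impossible for large $K$, and (7-3) is proved.

Put $g:=c_1^{-1}a^Nc_2$. By (7-3), the image under $\rho_g$ of each $\gamma\in\mathcal W(\Sigma')$ with $k(\gamma)\ge1$ is a product as in Lemma 7.1, with $r$ independent of $N$. Choose $N$ by that lemma. Then $\rho_g(\mathcal W(\Sigma'))$ is bounded and $\mathcal W(\Sigma')\cap\ker\rho_g=\{1\}$. Since $\mathcal W(\Sigma)^{-1}\mathcal W(\Sigma)\subset\mathcal W(\Sigma')$, the map $\rho_g$ is injective on $\mathcal W(\Sigma)$. ∎

### 7.2. Zariski dense subgroups of $\mathrm{PSL}_n(\mathbb R)$

Let $G\subset\mathrm{PSL}_n(\mathbb R)$ be a countable group whose preimage in $\mathrm{SL}_n(\mathbb R)$ is Zariski dense. We represent its elements by matrices, up to sign. Put
$$\bar\sigma:=\sigma/\|\sigma\|,\qquad\delta(\sigma):=\|\wedge^2\sigma\|/\|\sigma\|^2,\qquad(p\otimes q)v:=\langle v,q\rangle p.$$
Thus $\delta(\sigma)$ is the second singular value of $\bar\sigma$. The letters $p,q$ denote unit vectors. The projective space carries the metric $d([p],[p']):=\|p\wedge p'\|$.

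Let $\mathcal F$ be the space of *flags* $([p],[q])$ with $p\perp q$. The group $\mathrm{SL}_n(\mathbb R)$ acts transitively on it by
$$\sigma([p],[q]):=([\sigma p],[(\sigma^\top)^{-1}q]).$$
Fix a minimal closed $G$-invariant set $\Lambda\subset\mathcal F$. We record three standard properties of $\Lambda$.

**(I)** *A proper algebraic subset of $\mathcal F$ meets $\Lambda$ in a nowhere dense subset of $\Lambda$.*

Otherwise, by minimality, finitely many of its translates cover $\Lambda$. Pulling them back by an orbit map, we cover $G$ by finitely many proper algebraic subsets of $\mathrm{SL}_n(\mathbb R)$. This contradicts Zariski density.

**(II)** *For any two flags $([p_\epsilon],[q_\epsilon])\in\Lambda$, $\epsilon=\pm1$, and any $\eta>0$, there is $g\in G$ such that, with suitable signs of the matrices,*
$$\big\|\overline{g^\epsilon}-p_\epsilon\otimes q_{-\epsilon}\big\|<\eta,\qquad\epsilon=\pm1.\tag{7-4}$$

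Indeed, $G$ contains an element $a$ whose eigenvalues have pairwise distinct moduli [BeQu, Theorem 6.36]. By (I), some flag in $\Lambda$ is in general position with respect to the eigenvectors of $a$. Hence $\Lambda$ contains the attracting flags of $a$ and $a^{-1}$. By minimality, some $c_1,c_{-1}\in G$ move these two flags close to the given ones. Take $g:=c_1a^Nc_{-1}^{-1}$ with $N$ large.

The third property rests on the following result.

**Guivarc'h's regularity theorem ([Gu], [BeQu, Theorem 14.1]).** *Let a probability on $\mathrm{SL}_n(\mathbb R)$ have a finite exponential moment, and let its support generate a Zariski dense semigroup. Then it has a unique stationary probability on the projective space. There are $C,\alpha>0$ such that this measure gives mass at most $Cr^\alpha$ to the $r$-neighborhood of any hyperplane, for all $r>0$.*

**(III)** *There are $C,\alpha>0$ and a probability $\nu$ with support $\Lambda$ such that both marginals of $\nu$ give mass at most $Cr^\alpha$ to the $r$-neighborhood of any hyperplane.*

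To see this, take a fully supported probability with a finite exponential moment on the preimage of $G$. Let $\nu$ be a stationary probability on $\Lambda$. It has full support by minimality, and the theorem applies to both of its marginals.

Fix this $\alpha$, and let $\mathcal H^\alpha$ be the $\alpha$-dimensional Hausdorff measure. Suppose that $\sum_{\sigma\in\Sigma}\delta(\sigma)^\alpha<\infty$. Then every limit of the matrices $\bar\sigma$ along a sequence of distinct elements of $\Sigma$ has the form $p\otimes q$. Denote by $\partial\Sigma$ the compact set of all lines $[p]$ that arise in this way. The corresponding lines $[q]$ form $\partial(\Sigma^\top)$.

**Proposition 7.3.** *The sets $\Sigma\subset G$ such that*
$$\sum_{\sigma\in\Sigma}\delta(\sigma)^\alpha<\infty\quad\text{and}\quad\mathcal H^\alpha(\partial\Sigma)=\mathcal H^\alpha(\partial(\Sigma^\top))=0$$
*form a ping-pong family.*

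*Proof.* A translation changes $\delta$ by a bounded factor and moves the two limit sets by Lipschitz maps. So (a) holds. To verify (b), take a set $\Sigma\ni1$ from the family.

*Choice of $g$.* Consider the flags $([p],[q])\in\Lambda$ such that $p$ is orthogonal to some line in $\partial(\Sigma^\top)$ or $q$ is orthogonal to some line in $\partial\Sigma$. They form a closed set. The two limit sets can be covered by balls of radii $r_i$ with $\sum r_i^\alpha$ arbitrarily small. So this closed set is $\nu$-null by (III), and hence nowhere dense in $\Lambda$.

For $\sigma\ne1$, the equation $\langle\sigma p,q\rangle=0$ defines a proper algebraic subset of $\mathcal F$, because $\sigma$ is not scalar. By (I) and the Baire theorem, we can choose, one after the other, two flags $([p_\epsilon],[q_\epsilon])\in\Lambda$ outside the above closed set such that $\langle\sigma p_{\epsilon'},q_{-\epsilon}\rangle\ne0$ for all $\sigma\in\Sigma$ and $\epsilon,\epsilon'=\pm1$. The only exception is the case $\sigma=1$, $\epsilon'=-\epsilon$.

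These inner products also do not vanish at the limit points of the matrices $\bar\sigma$. By compactness, there is $c\in(0,1]$ such that, with the same exception,
$$|\langle\bar\sigma p_{\epsilon'},q_{-\epsilon}\rangle|\ge c.\tag{7-5}$$
Let $K:=(2/c)^{2\alpha}\sum_{\sigma\in\Sigma}\delta(\sigma)^\alpha\ge1$. Choose $0<\eta\le c^2/8$ with $4K^2\eta^\alpha\le1$, and take $g$ satisfying (7-4). Then $\delta(g^{\pm1})<\eta$.

*Ping-pong.* Let $B_\epsilon\subset\mathbb R^n$ be the closed ball of radius $c/2$ centered at $p_\epsilon$. Take $v\in B_{\epsilon'}$ and $\sigma\in\Sigma$. Then $\|v\|\le2$, and (7-5) with $\epsilon=\epsilon'$ gives
$$\|\bar\sigma v\|\ge c/2.\tag{7-6}$$
Outside the exceptional case, the number $s:=\langle\bar\sigma v,q_{-\epsilon}\rangle$ satisfies $|s|\ge c/2$. The vector $\overline{g^\epsilon}\bar\sigma v$ is within $2\eta\le|s|c/2$ of $sp_\epsilon$. Thus
$$\overline{g^\epsilon}\,\bar\sigma v\in sB_\epsilon,\qquad|s|\ge c/2.\tag{7-7}$$

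Let $\gamma\in\mathcal W(\Sigma)$ be as in (6-1). Call a sign $\epsilon$ *admissible* for $\gamma$ if there is no cancellation in $\gamma t^\epsilon$. At least one sign is admissible. Let $\Pi$ be the product of the normalized factors of $\rho_g(\gamma)$. By (7-6) and (7-7), $\|\Pi v\|\ge(c/2)^{k+1}$ for $v\in B_\epsilon$ when $\epsilon$ is admissible. Also, $\|\wedge^2\Pi\|\le\eta^k\prod_i\delta(\sigma_i)$. Putting
$$\Delta(\gamma):=(2/c)^{2k+2}\,\eta^k\prod_{i=0}^k\delta(\sigma_i),$$
we obtain, for admissible $\epsilon$,
$$\delta(\rho_g(\gamma))\le\Delta(\gamma),\qquad\operatorname{diam}[\rho_g(\gamma)B_\epsilon]\le4\Delta(\gamma).\tag{7-8}$$
For $k\ge1$, the choice of $\eta$ gives
$$\sum_{k(\gamma)=k}\Delta(\gamma)^\alpha\le K^{k+1}(2\eta^\alpha)^k\le2^{-k}.\tag{7-9}$$
Hence $\delta(\rho_g(\gamma))<1$, and so $\rho_g(\gamma)\ne1$, whenever $k(\gamma)\ge1$. Furthermore, $\sum_{\gamma\in\mathcal W(\Sigma)}\delta(\rho_g(\gamma))^\alpha<\infty$. Since $\delta>0$, it follows that $\rho_g$ is finite-to-one on $\mathcal W(\Sigma)$. It also follows that $\Sigma':=\rho_g(\mathcal W(\Sigma))$ satisfies the summability condition.

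*The new limit sets.* Let $p\otimes q$ be a limit of $\overline{\rho_g(\gamma_j)}$, where the $\gamma_j\in\mathcal W(\Sigma)$ are distinct. We may assume that a single sign $\epsilon$ is admissible for all $\gamma_j$. Choose $v\in B_\epsilon$ with $\langle v,q\rangle\ne0$. Then $[p]=\lim_j[\rho_g(\gamma_j)v]$.

For $i\le k(\gamma_j)$, let $\gamma_{j,i}$ be the initial segment of $\gamma_j$ ending with its coefficient $\sigma_i$. By (7-7), $[\rho_g(\gamma_j)v]$ lies in $[\rho_g(\gamma_{j,i})B_{\epsilon'}]$ for some sign $\epsilon'$ admissible for $\gamma_{j,i}$. There are two cases.

Suppose that for every $i$ there are only finitely many different $\gamma_{j,i}$. Then $k(\gamma_j)\to\infty$, and $[p]$ belongs to
$$\bigcap_{i\ge1}\ \bigcup\big\{[\rho_g(\gamma)B_{\epsilon'}]:\gamma\in\mathcal W(\Sigma),\ k(\gamma)=i,\ \epsilon'\text{ admissible for }\gamma\big\}.$$
This set is $\mathcal H^\alpha$-null by (7-8) and (7-9).

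Otherwise, take the least $i$ for which there are infinitely many different $\gamma_{j,i}$. Along a subsequence, $\gamma_{j,i}=\gamma\sigma^{(j)}$ with $\gamma$ fixed and with distinct $\sigma^{(j)}\in\Sigma$. By (7-6), every accumulation point of a sequence $[\sigma^{(j)}v_j]$ with $v_j\in B_1\cup B_{-1}$ lies in $\partial\Sigma$. Hence $[p]$ belongs to $G\,\partial\Sigma$, which is also $\mathcal H^\alpha$-null.

Thus $\mathcal H^\alpha(\partial\Sigma')=0$. Transposition reverses reduced words. It preserves (7-4) and (7-5) if we interchange $p_\epsilon$ and $q_{-\epsilon}$. So the same argument gives $\mathcal H^\alpha(\partial(\Sigma'^\top))=0$. ∎

Theorem 6.4 and Propositions 7.2 and 7.3 yield part (B) of the Main Result.

**Theorem 7.4.** *Let a countable group $G$ be either acylindrically hyperbolic and ICC, or Zariski dense in $\mathrm{PSL}_n(\mathbb R)$, $n\ge2$. Then $G$ has a free irreducible action by automorphisms of $(\mathbb Z/2\mathbb Z)^{\mathbb N}$.*
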